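\documentclass{amsart}
\usepackage{amssymb,mathtools}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\DeclareMathOperator{\cdim}{Confdim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gm}{\gamma}
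\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\del}{\partial}
\numberwithin{equation}{section}

\begin{document}

\title[Conformal dimension for few-relator random groups]{Asymptotic behavior of conformal dimension for few-relator random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F65, 20P05; Secondary 20F06, 20F67, 30L10}
\keywords{Random group, conformal dimension, quasi-isometry, $\ell^p$-cohomology, Garland's method}

\begin{abstract}
We determine the conformal dimension of a random group with $n$ generators and $m$ relators of length $L$ up to an error $L^{-1+o(1)}$. The earlier estimate, due to Mackay, has an error of order $\log\log L/\log L$ and does not separate the dimension from $2$. When the Euler characteristic is nonzero, our formula shows that the quasi-isometry type of the group recovers $L$ up to a polylogarithmic additive error. It also shows that two independent groups whose relators are uniformly random words of length $L$ are not quasi-isometric, with probability tending to one. The proof rests on a deterministic estimate in terms of a spectral defect summed over links, a quantity suggested by the quantitative cohomology vanishing theorem of Hino and Kanazawa.
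\end{abstract}

\maketitle

\section{Introduction}
Random presentations have served as a model of a typical finitely presented group since the work of Gromov~\cite{Gr} and of Arzhantseva and Ol'shanskii~\cite{AO}. Fix a set $S$ of $n\ge2$ generators and an integer $m\ge1$, and consider
\[
G=\la S\mid r_1,\dots,r_m\ra
\]
with independent random relators. In the few-relator model $\cG(n,m,L)$, each $r_i$ is uniform among the nonempty cyclically reduced words of length at most $L$. In its plain-word version $\cW(n,m,L)$, each $r_i$ is uniform among all $(2n)^L$ words of length $L$ over $S\cup S^{-1}$. In both models, $G$ is asymptotically almost surely (a.a.s.) a hyperbolic group of Euler characteristic $1-n+m$ as $L\to\infty$.

A basic problem is to tell these groups apart. Up to isomorphism, this is achieved by the rigidity theorems in \cite{KSS,Ka}. The classification up to quasi-isometry is harder, because few invariants are available. The principal one is the conformal dimension of the boundary, which goes back to Pansu~\cite{Pa}. We write $\cdim(\del G)$ for the infimum of the Hausdorff dimensions of the Ahlfors regular metrics on $\del G$ that are quasisymmetric to a visual metric. The problems of estimating this invariant and of distinguishing random groups were raised by Gromov~\cite[Section~9.B]{Gr} and Ollivier~\cite[Section~IV.b]{Ol}. When the number of relators grows exponentially with $L$, the dimension tends to infinity~\cite{M1,M2,Fr}, so infinitely many quasi-isometry types occur. For a fixed number of relators, Mackay found a different behavior.

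\begin{theorem}[{\cite{M2}}]\label{thm:Mackay}
There is a constant $C$ such that $G\sim\cG(n,m,L)$ a.a.s.\ satisfies
\[
|\cdim(\del G)-2|\le C\,\frac{\log\log L}{\log L}.
\]
\end{theorem}

This leaves open whether the dimension is smaller than, equal to, or larger than $2$. The $\ell^2$-Betti numbers of $G$ have since been determined~\cite{KKW,DS}, but they depend only on $n$ and $m$. Thus these results do not exclude the possibility that, for given $n$ and $m$, almost all the groups are quasi-isometric to each other.

Our approach has a parallel in random topology. Garland's method~\cite{Ga,BS} derives the vanishing of cohomology from a spectral gap in every link, and it has been applied to the conformal dimension of groups with many relators (see, e.g.,~\cite{DM}). Hino and Kanazawa showed that the method remains useful when some links have no gap.

\begin{theorem}[{\cite[Theorem~2.5]{HK}}]\label{thm:HK}
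Let $Y$ be a finite simplicial complex and $D\ge1$. For each $(D-2)$-simplex, count the eigenvalues in $[0,1-D^{-1}]$ of the random walk Laplacian on its link, omitting one trivial eigenvalue. The sum of these counts is at least the $(D-1)$-th reduced Betti number of $Y$.
\end{theorem}

In random models, they control the counts through traces, which requires only expected numbers of closed walks. We also use traces, to control the error in locating the exponent at which the $\ell^p$-cohomology of $G$ appears. Set
\begin{equation}\label{eq:kappa}
\rho=\frac1{2n-1},\qquad \kappa(p)=\frac{(1-\rho)^2}{n}\sum_{t=1}^\infty t^p\rho^{t-1},
\end{equation}
so that $\kappa(2)=1/(n-1)$. For large $L$, the equation
\[
L^{p-2}=m\,\kappa(p)
\]
has exactly one solution in $[3/2,3]$, which we call $p_L$. The main results are the next two theorems.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $m\ge1$. There is a constant $C$ such that $G\sim\cG(n,m,L)$ a.a.s.\ satisfies
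\[
|\cdim(\del G)-p_L|\le\frac{(\log L)^C}{L}.
\]
In particular, a.a.s.,
\[
\cdim(\del G)=2+\frac{\log\bigl(m/(n-1)\bigr)}{\log L}+O\Bigl(\frac1{(\log L)^2}\Bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:QI}
Let $n\ge2$, $m\ge1$, and $m\ne n-1$.
\begin{enumerate}
\item There is a constant $C$ such that, if $L'\ge L+(\log L)^C$, then $G\sim\cG(n,m,L)$ and $G'\sim\cG(n,m,L')$ are a.a.s.\ not quasi-isometric.
\item For $G\sim\cW(n,m,L)$,
\[
\lim_{L\to\infty}\sup_H\P(G\text{ is quasi-isometric to }H)=0,
\]
where $H$ ranges over all finitely generated groups. Hence two independent samples of $\cW(n,m,L)$ are a.a.s.\ not quasi-isometric.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:main}, $\cdim(\del G)-2$ has the sign of the Euler characteristic whenever the latter is nonzero. In the negative case, our estimates combine with theorems of Kielak and Linton~\cite{KL} and of Linton~\cite{Li} to give the following by-product. One-relator groups are treated in~\cite{Li}.

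\begin{cor}\label{cor:LQC}
If $m\le n-2$, then, in either model, a.a.s.\ every finitely generated subgroup of $G$ is quasiconvex and separable.
\end{cor}

Two cases of the quasi-isometry problem are not decided here. If $m=n-1$, then $p_L=2$ for every $L$, and Theorem~\ref{thm:main} does not separate the groups. Also, the relator lengths in $\cG(n,m,L)$ fluctuate too little for us to separate two samples with the same $L$.

The results are deduced from a deterministic estimate, Theorem~\ref{thm:det}. We attach a link to every short path in the Cayley complex. For paths longer than about $\log_{2n-1}L$, most of these links are disconnected, so a spectral gap in every link cannot be expected. Following \cite{HK}, we assign a defect to each link, measure it by a trace, and use only the sum of the defects. Theorem~\ref{thm:HK} is not applied literally, since our complexes are polygonal and $p\ne2$. Our local-to-global step is Proposition~\ref{prop:Garland}, which resembles the norm inequality \cite[Lemma~2.9]{HK}. Uniform convexity then makes the final error linear in the total defect, which is essential for Theorem~\ref{thm:QI}~(2). For the upper bound, we build cocycles by pushing a discrepancy to the far side of each cell. This idea comes from Bourdon and Kleiner~\cite{BK} and Mackay~\cite{M2}.

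Section~2 introduces the defect and proves the deterministic estimate. Section~3 bounds the defect of a random presentation. Section~4 contains the proofs of the results above and a more explicit description of $p_L$.

\begin{notation}
Constants may depend on $n$, $m$, and the parameter $K$ of Section~2, but on nothing else, and $L$ is always large in terms of these. For $x,y\ge0$,
\begin{itemize}
\item $\tO(x)$ denotes a quantity of absolute value at most $(\log L)^Cx$ for a constant $C$; and
\item $x\asymp y$ means that $x/y$ lies between two positive constants.
\end{itemize}
For $a\in\R$ and $r>0$, we put $a^{\la r\ra}=|a|^r\sgn a$ and $a_+=\max\{a,0\}$. The length of a word or a path $u$ is $|u|$.
\end{notation}

\section{Bounds of conformal dimensions of small cancellation groups}
\subsection{Preliminaries and statement of results}
Fix $K\ge3$. Let $r_1,\dots,r_m$ be cyclically reduced words of lengths $L_1,\dots,L_m$, and put
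\[
L=\max_iL_i,\qquad P=\lceil K\log L\rceil.
\]
For a nonempty word $u$, let $N_i(u)$ be the total number of occurrences of $u$ in the two cyclic words $r_i$ and $r_i^{-1}$. Write $\nu_j=\rho^{j-1}/n$. There are $2/\nu_j$ reduced words of length $j$, and the average of $N_i$ over them is $L_i\nu_j$.

\begin{definition}
The presentation $G=\la S\mid r_1,\dots,r_m\ra$ is \emph{admissible} if $\min_iL_i\ge L/K$ and $\sum_iN_i(u)\le1$ for every word $u$ of length $P+1$.
\end{definition}

We assume admissibility throughout this section. The presentation then satisfies the small cancellation condition $C'(1/12)$ and has no proper powers. Hence $G$ is hyperbolic and its Cayley complex $X$ is contractible. A \emph{cell} means a $2$-cell of $X$. It has type $i$ if it is attached along $r_i$.

Let $\tau$ be a reduced word, possibly empty, regarded as a path in $X$. Every cell containing $\tau$ joins two of the edges that prolong $\tau$. The resulting multigraph is the \emph{link} of $\tau$; for the empty word, it is the usual link of a vertex. Its edges of type $i$ are recorded by the matrix
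\[
A_i[\tau]=\bigl(N_i(a\tau b)\bigr)_{a,b\in S\cup S^{-1}}.
\]
Let $\bar A_i[\tau]$ be the matrix whose $(a,b)$-entry is $L_i\nu_{|\tau|+2}$ if $a\tau b$ is reduced, and zero otherwise.

\begin{definition}
The \emph{defect} of the link of $\tau$ and the \emph{total defect} are
\[
\gm(\tau)=\frac1{L^2}\sum_{i=1}^m\tr\Bigl((A_i[\tau]-\bar A_i[\tau])(A_i[\tau]-\bar A_i[\tau])^{\mathsf T}\Bigr),
\qquad
\gm=\sum_{|\tau|\le P}\gm(\tau).
\]
\end{definition}

Thus $\gm(\tau)/\alpha^2$ bounds the number of singular values of $A_i[\tau]-\bar A_i[\tau]$ above $\alpha L$. Summing over reduced words, put
\[
\Gamma_j=\sum_{i=1}^m\sum_{|u|=j}\bigl(N_i(u)-L_i\nu_j\bigr)^2,
\]
so that $L^2\gm=\Gamma_2+\dots+\Gamma_{P+2}$. We shall use the bounds
\begin{equation}\label{eq:basic}
\nu_{P+1}\le L^{-1}\le\gm,\qquad \Gamma_j\le2nL^2\gm\quad(1\le j\le6P).
\end{equation}
To verify them, note that $N_i$ takes only the values $0$ and $1$ on words of length $j>P$. This gives $L\nu_{P+1}\le1$ and $\Gamma_j=2\sum_iL_i(1-L_i\nu_j)$ for $j>P$. Hence $\Gamma_{P+2}\ge\frac43\sum_iL_i$, and $\Gamma_j\le\frac32\Gamma_{P+2}$ for $j>P$. Finally, $\Gamma_1\le(2n-1)\Gamma_2$ by the Cauchy--Schwarz inequality.

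With $\kappa$ as in \eqref{eq:kappa}, define
\[
\Theta(p)=\kappa(p)\sum_{i=1}^mL_i^{2-p}.
\]
Then $\Theta(2)=m/(n-1)$ and
\begin{equation}\label{eq:slope}
(\log\Theta)'(p)=-\log L+O(1)\qquad(3/2\le p\le3).
\end{equation}
Therefore $\Theta(p)=1$ has a unique solution $p_*=p_*(L_1,\dots,L_m)$ in $[3/2,3]$, and
\begin{equation}\label{eq:pstar}
p_*=2+\frac{\log\bigl(m/(n-1)\bigr)}{\log L+O(1)}.
\end{equation}

We next recall the relation between conformal dimension and cohomology. For $f\colon G\to\R$, let $df$ be the function on oriented edges given by the increments of $f$, and put
\[
\ell^pH^1(G)=\{f\mid df\in\ell^p\}\big/\bigl(\ell^p(G)+\R\bigr).
\]
Let $\mathcal A_p$ be the set of boundary values of those $f$ with $df\in\ell^p$ that extend continuously to $G\cup\del G$. This set increases with $p$, and it consists of constants if $\ell^pH^1(G)=0$.

\begin{theorem}[{\cite[Theorem~3.8]{BK}}]\label{thm:BK}
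For a one-ended hyperbolic group $G$, $\cdim(\del G)$ is the infimum of the $p\ge1$ for which $\mathcal A_p$ separates the points of $\del G$.
\end{theorem}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:det}
There exist $C$ and $L_0$, depending only on $n$, $m$, and $K$, with the following property. If the presentation is admissible, $L\ge L_0$, and $\gm\le L^{-1/K}$, then $G$ is one-ended and
\[
|\cdim(\del G)-p_*|\le(\log L)^C\sum_{|\tau|\le P}\gm(\tau).
\]
\end{theorem}

Its hypotheses are in force until the end of the section.

\subsection{Auxiliary operators}
Write $\del c$ for the oriented boundary of a cell $c$ and $L_c$ for its length. Greendlinger's lemma \cite[Theorem~V.4.4]{LS} states the following in our setting.
\begin{itemize}
\item[(G)] Every nontrivial reduced closed path in $X$ has a subpath that runs along more than three quarters of the boundary of some cell.
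\end{itemize}
In particular, the Cayley graph has girth at least $3L/(4K)$. By admissibility, a path of length $P+1$ runs along at most one cell. The next lemma is standard.

\begin{lemma}\label{lem:convex}
Each $\del c$ is an embedded cycle and contains every geodesic between two of its vertices. If two distinct cells meet, they meet in an arc with at most $P$ edges, possibly a single vertex.
\end{lemma}
\begin{proof}
If $\del c$ were not embedded, it would have a nontrivial closed subpath of length at most $L_c/2$. The cell supplied by (G) for this subpath would be $c$ itself, which is impossible.

If convexity failed, some nontrivial geodesic $g$ would have both ends on $\del c$ and no edge in $\del c$. Close it up by a shortest arc $\alpha$ of $\del c$, and let $\lambda\subset\del c'$ be the subpath supplied by (G). If $c'=c$, then $\lambda\subset\alpha$. Otherwise, $\lambda$ has at most $P$ edges in $\alpha$ and at most $L_{c'}/2$ edges in $g$. In both cases $\lambda$ is too short. The last assertion follows because an intersection of convex subgraphs is convex.
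\end{proof}

Consequently, a reduced path with label $u$ and $1\le|u|\le6P$ lies on exactly $N_i(u)$ cells of type $i$. We evaluate $N_i$ on paths through their labels.

Fix a vertex $o$, called the root. No constant below depends on this choice. For each cell $c$, choose a vertex $a_c\in\del c$ nearest to $o$, and let $h_c(x)$ be the distance from $a_c$ to $x\in\del c$.

\begin{lemma}\label{lem:sep}
Let $0\le R\le20P$ and $c\ne c'$. If $x\in\del c$ and $x'\in\del c'$ are at distance at most $R$, then $\min\{h_c(x),h_{c'}(x')\}\le R+2P$.
\end{lemma}
\begin{proof}
Suppose not. Let $g$ be a geodesic from $o$ to $a_c$, and let $\alpha$ be a shortest arc of $\del c$ from $a_c$ to $x$. Note that $g$ meets $\del c$ only at $a_c$. Define $g'$ and $\alpha'$ likewise, and let $\sg$ be a geodesic from $x$ to $x'$.

When $\alpha\sg\alpha'^{-1}$ is freely reduced, each of $\alpha$ and $\alpha'$ loses at most $R$ edges against $\sg$ and at most $P$ edges against the other. We obtain a reduced closed path
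\[
g\,\alpha_1\,\sg_1\,\alpha_1'^{-1}\,g'^{-1},\qquad |\alpha_1|>P,\quad|\alpha_1'|>P,\quad|\sg_1|\le R.
\]
Let $\lambda\subset\del c''$ be the subpath supplied by (G). If $\lambda$ has more than $P$ edges in $\alpha_1$, then $c''=c$. In that case $\lambda$ has no edge in $g$ and at most $P$ edges in $\alpha_1'$, so $|\lambda|\le L_c/2+R+P$. This is too short, and the same argument applies to $\alpha_1'$.

Hence $\lambda$ has at most $P$ edges in each of $\alpha_1$ and $\alpha_1'$, and it contains neither. Since $g$ and $g'$ are geodesics, $|\lambda|\le\max\{L_{c''}/2+P,\,R+2P\}$, which is again too short.
\end{proof}

We single out three arcs of $\del c$, each oriented along $\del c$:
\[
B_c=\{h_c\le3P\},\qquad F_c=\{h_c\ge3P\},\qquad I_c=\{h_c\ge13P\}.
\]
A cell $c'\ne c$ is a \emph{child} of $c$ if it shares an edge with $I_c$. Let $\Sigma_c$ be the set of edges that lie in $F_c$ or in $B_{c'}$ for some child $c'$ of $c$.

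\begin{lemma}\label{lem:arcs}
\begin{enumerate}
\item If $c'\ne c$, then $h_{c'}\le2P$ on $\del c'\cap F_c$. In particular, the arcs $F_c$ are pairwise disjoint.
\item A cell is a child of at most one cell, and an edge belongs to at most two of the sets $\Sigma_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Lemma~\ref{lem:sep} with $R=0$. It shows that $B_{c'}$ lies within distance $5P$ of $I_c$ whenever $c'$ is a child of $c$. By Lemma~\ref{lem:sep} with $R=10P$, the $5P$-neighborhoods of the arcs $I_c$ are pairwise disjoint. This proves (2).
\end{proof}

A $1$-cochain is a function $\om$ on oriented edges with $\om(\bar e)=-\om(e)$, where $\bar e$ is the reverse of $e$. A $2$-cochain is a function on cells. We regard oriented paths as finitely supported $1$-cochains, and we sum over unoriented edges in $\la\cdot,\cdot\ra$ and $\|\cdot\|_p$. Let $\dv\om(x)$ be the sum of $\om$ over the edges leaving $x$, and put
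\[
d\om(c)=\la\del c,\om\ra,\qquad \sB\om(c)=\la B_c,\om\ra,\qquad \sF\om(c)=\la F_c,\om\ra.
\]
For a $2$-cochain $\varphi$, put
\[
\sU\varphi=\sum_c\frac{\varphi(c)}{|I_c|}\,I_c,\qquad \sQ\varphi=\sB\sU\varphi.
\]
By Lemma~\ref{lem:arcs},
\begin{equation}\label{eq:identities}
d=\sB+\sF,\qquad \sF\sU=1,\qquad d\,\sU=1+\sQ.
\end{equation}

If $c'$ is a child of $c$, set $t(c,c')=\la I_c,\del c'\ra$. This is the signed length of the arc $I_c\cap\del c'$, so $1\le|t(c,c')|\le P$. Lemma~\ref{lem:arcs} gives
\begin{equation}\label{eq:Q}
\sQ\varphi(c')=\begin{cases}
t(c,c')\,\varphi(c)/|I_c|&\text{if $c'$ is a child of $c$},\\
0&\text{if $c'$ is not a child of any cell}.
\end{cases}
\end{equation}

\subsection{Localization}
From now on, let
\begin{equation}\label{eq:range}
|p-2|\le\frac{1+|\log(m/(n-1))|}{\log L},\qquad \frac1p+\frac1q=1.
\end{equation}
Then $L^p\asymp L^2$ and $L^{1/p}\asymp L^{1/q}\asymp L^{1/2}$. We first transfer Haagerup's inequality from the free group to $G$, in order to convert the traces defining $\gm$ into operator norms.

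\begin{lemma}\label{lem:conv}
Let $0\le j\le6P$, and let $k$ be a real function on the reduced words of length $j$. The operator $\sC_kf(x)=\sum_uk(u)f(xu)$ has norm $\tO(\|k\|_2)$ on $\ell^p(G)$.
\end{lemma}
\begin{proof}
On the free group, the corresponding operator has $\ell^2$-norm at most $(j+1)\|k\|_2$ by \cite[Lemma~1.4]{Ha}. The same bound holds for its compression to any subtree of the Cayley tree.

On each cell $c$, mark the two edges on which $h_c$ passes from $\lfloor L_c/4\rfloor$ to $\lfloor L_c/4\rfloor+1$. By (G), the unmarked edges form a forest. By Lemmas~\ref{lem:convex} and~\ref{lem:sep}, distinct marked edges are more than $20P$ apart.

Split $\sC_k$ according to whether the path from $x$ labeled by $u$ contains a marked edge. The paths without one give a direct sum of compressions to subtrees. The $6P$-neighborhoods of the marked edges are disjoint trees. The paths through a marked edge give the compression to its neighborhood, minus the direct sum of the compressions to the two halves of that neighborhood. Hence $\|\sC_k\|_{2\to2}\le3(j+1)\|k\|_2$.

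On $\ell^1$ and $\ell^\infty$, the norm is at most $\|k\|_1\le L^{O(1)}\|k\|_2$. Since $|1-2/p|=O(1/\log L)$, the Riesz--Thorin theorem finishes the proof.
\end{proof}

Take $p=2$, and let $k$ be the uniform probability on the reduced words of length $P+1$. Then $\|\sC_k\|_{2\to2}<1$ by \eqref{eq:basic}, so $G$ is nonamenable.

The next proposition is our local-to-global inequality.

\begin{prop}\label{prop:Garland}
Every $1$-cochain $\om\in\ell^p$ satisfies
\[
\|\om\|_p=\tO\bigl(L^{-1/2}\|\sB\om\|_p+\|\dv\om\|_p\bigr).
\]
\end{prop}
\begin{proof}
We use the Schur test: if the absolute row sums of a matrix are at most $a$ and its absolute column sums are at most $b$, then its $\ell^p$-norm is at most $a^{1/q}b^{1/p}$. An edge lies on at most $mL$ cells, so the transpose $\sB^*$ has norm $\tO(L^{1/2})$.

For an oriented edge $e$ on a cell $c$, let $W_{c,e}$ be the arc of $\del c$ with $12P-1$ edges that is centered at $e$ and oriented along $e$. Put
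\[
\sK\om(e)=\sum_{c\ni e}\la W_{c,e},\om\ra.
\]
This is a sum of terms $\om(e')$ indexed by triples $(c,e,e')$. The triples in which both edges lie in $B_c$ make up $\sB^*\sB\om(e)$. Among the triples with $e$ in $F_c$, each edge occurs $O(P)$ times as $e$, by Lemma~\ref{lem:arcs}~(1), and $O(PL)$ times as $e'$. For the triples with $e'$ in $F_c$, the two bounds are exchanged. Therefore
\begin{equation}\label{eq:K1}
\|\sK\om\|_p=\tO\bigl(L^{1/2}\|\sB\om\|_p+L^{1/2}\|\om\|_p\bigr).
\end{equation}

We now express $\sK$ through the links. For functions on oriented edges, let
\[
T_j\om(e)=\sum_\pi\sum_{i=1}^mN_i(\pi)\,\om(\text{last edge of }\pi),
\]
where $\pi$ ranges over the reduced paths of length $j$ with first edge $e$. With $\eps_1=1/2$ and $\eps_j=1$ for $j\ge2$,
\begin{equation}\label{eq:K2}
\sK\om(e)=\sum_{j=1}^{6P}\eps_j\bigl(T_j\om(e)-T_j\om(\bar e)\bigr).
\end{equation}
Let $T$ be the nonbacktracking operator, which sums a function over the $2n-1$ edges that can follow $e$. Write $\Lambda=\sum_iL_i$. Under the identification of oriented edges with $G\times(S\cup S^{-1})$, the operator $T_j-\Lambda\nu_jT^{j-1}$ is a $2n\times2n$ matrix of operators $\sC_k$. Each $k$ is supported on words of length $j-1$ and satisfies $\|k\|_2^2\le m\Gamma_j$. By Lemma~\ref{lem:conv} and \eqref{eq:basic},
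\[
\|T_j-\Lambda\nu_jT^{j-1}\|_{p\to p}=\tO(L\gm^{1/2}).
\]

Since $\om$ is antisymmetric, $T\om=\om+g$, where $g(e)$ is the value of $\dv\om$ at the terminal vertex of $e$. Thus $T^{j-1}\om-\om=\sum_{i=0}^{j-2}T^ig$. As $\|T\|_{p\to p}\le\rho^{-1}$, we get
\[
\nu_j\|T^{j-1}\om-\om\|_p=O(\|\dv\om\|_p).
\]
Substitute these two estimates into \eqref{eq:K2}. With $\beta=2\Lambda\sum_{j\le6P}\eps_j\nu_j\ge L/n$, the result is
\[
\|\sK\om-\beta\om\|_p=\tO\bigl(L\gm^{1/2}\|\om\|_p+L\|\dv\om\|_p\bigr).
\]
Combine this with \eqref{eq:K1}. Because $\gm\le L^{-1/K}$, the error terms containing $\|\om\|_p$ total at most $\beta\|\om\|_p/2$, and the claim follows.
\end{proof}

We turn to the overlaps of a cell with its children. Put $\mu_i=(L_i/L)^{1-p}\asymp1$, and write $\mu_c=\mu_i$ for a cell of type $i$. We use the weighted norm
\[
\|\varphi\|_\mu=\Bigl(\sum_c\mu_c|\varphi(c)|^p\Bigr)^{1/p}
\]
on $2$-cochains. Put $M(u)=\sum_i\mu_iN_i(u)$ and $\bar M_j=\nu_j\sum_i\mu_iL_i$. Both are $O(L)$, and \eqref{eq:basic} gives
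\begin{equation}\label{eq:M}
\sum_{|u|=j}(M(u)-\bar M_j)^2=O(L^2\gm)\qquad(1\le j\le6P).
\end{equation}
For $r>0$ and $s\ge1$, let $b_r(s)=s^r-2(s-1)^r+(s-2)_+^r$. Summing these second differences twice, we obtain
\begin{equation}\label{eq:second}
t^r=\sum_{s=1}^t(t-s+1)\,b_r(s).
\end{equation}
In other words, $t^r$ is the sum of $b_r(|\sg|)$ over the nontrivial subarcs $\sg$ of an arc of length $t$.

\begin{lemma}\label{lem:Qnorm}
For every $2$-cochain $\varphi\in\ell^p$,
\[
\|\sQ\varphi\|_\mu^p=\bigl(1+\tO(\gm)\bigr)\,\Theta(p)\,\|\varphi\|_\mu^p.
\]
\end{lemma}
\begin{proof}
Let $c$ have type $i$, and let $Z_c$ be the sum of $\mu_{c'}|t(c,c')|^p$ over its children. By \eqref{eq:second},
\[
Z_c=\sum_{s=1}^Pb_p(s)\sum_{\sg\subset I_c,\ |\sg|=s}\bigl(M(\sg)-\mu_c\bigr).
\]
Dropping $\mu_c$ and letting $\sg$ range over all arcs of length $s$ in $\del c$ changes the inner sum by $O(PL)$. Since $M(u)=M(u^{-1})$,
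\begin{align*}
\sum_{\sg\subset\del c,\ |\sg|=s}M(\sg)&=\frac12\sum_{|u|=s}N_i(u)M(u)\\
&=L_i\bar M_s+\frac12\sum_{|u|=s}\bigl(N_i(u)-L_i\nu_s\bigr)\bigl(M(u)-\bar M_s\bigr).
\end{align*}
The last sum is $O(L^2\gm)$ by \eqref{eq:basic} and \eqref{eq:M}. Moreover, $\sum_{s\ge1}b_p(s)\nu_s=\kappa(p)$, and the terms with $s>P$ contribute $\tO(1/L)$ by \eqref{eq:basic}. Hence
\[
Z_c=\kappa(p)L_i\sum_j\mu_jL_j+\tO(L^2\gm)=\bigl(1+\tO(\gm)\bigr)L_iL^{p-1}\Theta(p).
\]
As $|I_c|=L_i-26P$, we have $Z_c/|I_c|^p=(1+\tO(\gm))\mu_c\Theta(p)$. It remains to note that $\|\sQ\varphi\|_\mu^p=\sum_c|\varphi(c)|^pZ_c/|I_c|^p$ by \eqref{eq:Q}.
\end{proof}

The following lemma will show that spreading $\varphi(c)$ evenly along $I_c$ nearly minimizes the $p$-energy passed to the children of $c$.

\begin{lemma}\label{lem:critical}
For each cell $c$, there are $\theta_c\in\R$ and a $1$-cochain $y_c$ supported in $\Sigma_c$ such that
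\[
\sum_{c'\text{ child of }c}\mu_{c'}\,t(c,c')^{\la p-1\ra}B_{c'}=\theta_cF_c+y_c,\qquad\|y_c\|_q=\tO(L^{3/2}\gm^{1/2}).
\]
\end{lemma}
\begin{proof}
For any choice of $\theta_c$, the cochain $y_c$ defined by this identity is supported in $\Sigma_c$. That set has $\tO(L^2)$ edges, so by \eqref{eq:range} it suffices to bound $\|y_c\|_2$.

Orient all arcs of $\del c$ along $\del c$. By \eqref{eq:second}, the left-hand side equals
\begin{equation}\label{eq:Ysum}
\sum_{s=1}^Pb_{p-1}(s)\sum_{\sg\subset I_c,\ |\sg|=s}Y_\sg,
\qquad
Y_\sg=\sum_{c'\ne c,\ \del c'\supset\sg}\mu_{c'}B_{c'}^\sg,
\end{equation}
where $B_{c'}^\sg$ is $B_{c'}$ oriented along $\sg$. Fix $s\le P$.

For an arc $\sg\subset\del c$ of length $s$, let $\pi$ range over the reduced paths obtained by adding between $1$ and $P$ edges at one end of $\sg$. Let $e_\pi$ be the added edge farthest from $\sg$, oriented along $\pi$. Put
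\[
Y'_\sg=M(\sg)\,\sg+\sum_\pi M(\pi)\,e_\pi,\qquad
\bar Y_\sg=\bar M_s\,\sg+\sum_\pi\bar M_{|\pi|}\,e_\pi.
\]
By the girth bound, the edges $e_\pi$ are distinct and lie outside $\sg$. Each word labels at most two of the paths $\pi$. Thus $\|Y'_\sg-\bar Y_\sg\|_2^2=\tO(L^2\gm)$ by \eqref{eq:M}.

Now let $\sg\subset I_c$. The cochain $Y'_\sg$ is the sum, over all cells $c'$ containing $\sg$, of $\mu_{c'}$ times the arc of $\del c'$ that prolongs $\sg$ by $P$ edges at both ends. For $c'\ne c$, this arc lies in $B_{c'}$ by Lemma~\ref{lem:arcs}~(1). By Lemma~\ref{lem:convex}, the remaining edges of $B_{c'}$ lie on no other cell containing $\sg$. Hence $\|Y_\sg-Y'_\sg\|_2^2=O(PL)$.

The support of $Y_\sg-\bar Y_\sg$ lies within distance $5P$ of $\sg$. Since $\del c$ is convex, each edge belongs to $O(P)$ of these supports. There are at most $L$ arcs $\sg$, so
\begin{equation}\label{eq:Ydiff}
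\Bigl\|\sum_{\sg\subset I_c,\ |\sg|=s}(Y_\sg-\bar Y_\sg)\Bigr\|_2^2=\tO(L^3\gm).
\end{equation}

Finally, consider the sum of $\bar Y_\sg$ over all arcs of length $s$ in $\del c$. Suppose that a prolongation $\pi$ follows $\del c$ for $j\ge0$ edges beyond $\sg$ and then leaves $\del c$ at a vertex $x$ along a path $\zeta$. Each such triple $(j,x,\zeta)$ arises exactly once from the terminal end of an arc and exactly once from the initial end of an arc. The two terms have the same coefficient $\bar M_{s+j+|\zeta|}$ and opposite orientations, so they cancel. The other terms lie on $\del c$ and give
\[
\sum_{\sg\subset\del c,\ |\sg|=s}\bar Y_\sg=\vartheta_s\,\del c,\qquad
\vartheta_s=s\bar M_s+2\sum_{j=1}^P\bar M_{s+j}=O(PL).
\]
Only $O(P)$ of these arcs are not contained in $I_c$, and $\|\bar Y_\sg\|_1=(s+2P)\bar M_s=O(PL)$. Also, $\del c-F_c$ has $6P$ edges. Therefore
\[
\Bigl\|\sum_{\sg\subset I_c,\ |\sg|=s}\bar Y_\sg-\vartheta_sF_c\Bigr\|_2=\tO(L).
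\]
Since $L\le L^{3/2}\gm^{1/2}$, this estimate, \eqref{eq:Ysum}, and \eqref{eq:Ydiff} prove the lemma with $\theta_c=\sum_{s\le P}b_{p-1}(s)\vartheta_s$.
\end{proof}

\subsection{Lower and upper bounds of conformal dimensions}
We keep the assumption \eqref{eq:range} and begin with the vanishing of cohomology.

\begin{prop}\label{prop:lower}
If $\ell^pH^1(G)\ne0$, then $\Theta(p)\le1+\tO(\gm)$.
\end{prop}
\begin{proof}
As $G$ is nonamenable, the simple random walk operator has norm less than one on $\ell^2(G)$, and hence on $\ell^p(G)$ by interpolation. Thus $\dv\circ\,d$ is invertible on $\ell^p(G)$. A nonzero class therefore has a representative $f$ for which $\om=df\in\ell^p$ satisfies
\[
\om\ne0,\qquad d\om=0,\qquad\dv\om=0.
\]
Put $\varphi=\sF\om=-\sB\om$. Then $\varphi\ne0$ by Proposition~\ref{prop:Garland}. By Lemma~\ref{lem:Qnorm}, we may normalize so that $\|\sQ\varphi\|_\mu=1$, and it suffices to prove
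\begin{equation}\label{eq:goal}
\|\varphi\|_\mu^p\ge1-\tO(\gm).
\end{equation}
We may assume that $\|\varphi\|_\mu\le1$.

Let $\om_1=\om-\sU\varphi$, $v=\sB\om_1$, and $x=\|v\|_\mu$. By \eqref{eq:identities},
\[
\sF\om_1=0,\qquad -\varphi=\sQ\varphi+v,\qquad x\le2.
\]
The divergence of $\sU\varphi$ is supported at the endpoints of the disjoint arcs $I_c$, where it equals $\pm\varphi(c)/|I_c|$. Hence $\|\dv\om_1\|_p=O(1/L)$, and Proposition~\ref{prop:Garland} yields
\begin{equation}\label{eq:om1}
\|\om_1\|_p=\tO\bigl(L^{-1/2}x+L^{-1}\bigr).
\end{equation}

By Taylor's formula, there is an absolute constant $c_0>0$ such that
\[
|a+b|^p\ge|a|^p+p\,a^{\la p-1\ra}b+c_0\,b^2(|a|+|b|)^{p-2}
\]
for $a,b\in\R$ and $3/2\le p\le3$. Take $a=\sQ\varphi(c')$ and $b=v(c')$, and sum over $c'$ with weights $\mu_{c'}$. If $p\ge2$, the last terms sum to at least $c_0x^p$. If $p<2$, they sum to at least $c_0x^2(1+x)^{p-2}$ by H\"older's inequality. Consequently,
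\begin{equation}\label{eq:convexity}
\|\varphi\|_\mu^p\ge1+pJ+\frac{c_0}3\,x^{\max\{p,2\}},
\qquad
J=\sum_{c'}\mu_{c'}\bigl(\sQ\varphi(c')\bigr)^{\la p-1\ra}v(c').
\end{equation}

From \eqref{eq:Q}, Lemma~\ref{lem:critical}, and $\sF\om_1=0$,
\[
J=\sum_c\Bigl(\frac{\varphi(c)}{|I_c|}\Bigr)^{\la p-1\ra}\la y_c,\om_1\ra.
\]
We have $|I_c|^{1-p}\asymp1/L$. H\"older's inequality, Lemma~\ref{lem:arcs}~(2), and \eqref{eq:om1} now give
\begin{align*}
|J|&\le\tO(L^{1/2}\gm^{1/2})\sum_c|\varphi(c)|^{p-1}\bigl\|\om_1|_{\Sigma_c}\bigr\|_p\\
&\le\tO(L^{1/2}\gm^{1/2})\,\|\om_1\|_p=\tO\bigl(\gm^{1/2}x+\gm\bigr),
\end{align*}
where the last step also uses $\gm\ge1/L$.

If $x\le\gm^{1/2}$, then \eqref{eq:goal} follows from \eqref{eq:convexity} at once. Otherwise $L^{-1/2}\le x\le2$, so $x^{\max\{p,2\}}\asymp x^2$ by \eqref{eq:range}. In this case, \eqref{eq:goal} follows by completing the square in \eqref{eq:convexity}.
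\end{proof}

We next construct cocycles on the other side of the threshold.

\begin{prop}\label{prop:upper}
There is a constant $C$ such that, if $\Theta(p)\le1-\gm(\log L)^C$, then $d$ maps the $1$-cochains in $\ell^p$ onto the $2$-cochains in $\ell^p$, and $\mathcal A_p$ separates the points of $\del G$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:Qnorm}, we can choose $C$ so that $\sQ$ has norm less than one for $\|\cdot\|_\mu$, whatever the root. Then $\sU\sum_{k\ge0}(-\sQ)^k$ is a bounded right inverse of $d$ by \eqref{eq:identities}.

Let $\xi\ne\xi'$ be points of $\del G$, and let $g$ be a geodesic line from $\xi$ to $\xi'$. If some subarc of $g$ with $2P+1$ edges lies on a cell $c_1$, let $e$ be the middle edge of this subarc. Otherwise, let $e$ be any edge of $g$. Orient $e$ along $g$, and take its initial vertex as the root $o$. Put
\[
\psi_k=(-\sQ)^k\,de,\qquad\om=e-\sum_{k\ge0}\sU\psi_k.
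\]
Then $\om\in\ell^p$ and $d\om=0$. Since $X$ is simply connected, $\om=df$ for some $f$.

The cochain $\psi_0$ equals $\pm1$ on the cells containing $e$ and vanishes elsewhere. Put $\eta=P/\min_c|I_c|=O(P/L)$. By \eqref{eq:Q}, $\sU\psi_k$ is supported within distance $(k+1)L$ of $o$, and
\begin{equation}\label{eq:decay}
\|\sU\psi_k\|_\infty=O(\eta^k/L).
\end{equation}
Thus $|\om|$ decays exponentially with the distance from $o$. A geodesic has at most $2r$ edges within distance $r$ of $o$. Hence the sum of $|\om|$ along a geodesic tends to zero uniformly as the distance of that geodesic from $o$ tends to infinity. By hyperbolicity, $f$ extends continuously to $\del G$, and
\begin{equation}\label{eq:increment}
f(\xi')-f(\xi)=1-\sum_{k\ge0}\la g,\sU\psi_k\ra.
\end{equation}

By \eqref{eq:decay}, the terms with $k\ge1$ contribute $O\bigl(\sum_{k\ge1}(k+1)\eta^k\bigr)=O(\eta)$. A cell $c$ contributes to the term with $k=0$ only if it contains $e$ and $I_c$ meets $g$. In that case $a_c=o$, and by Lemma~\ref{lem:convex}, $g\cap\del c$ is an arc through $e$ with at least $13P$ edges. It follows that $c_1$ exists and shares $P+1$ consecutive edges with $c$, so $c=c_1$. Therefore
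\[
|\la g,\sU\psi_0\ra|\le\max_c\frac{L_c/2}{L_c-26P}\le\frac23.
\]
The right-hand side of \eqref{eq:increment} is thus positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $\eps=\gm(\log L)^C$, where $C$ exceeds the exponents in Propositions~\ref{prop:lower} and~\ref{prop:upper}. By \eqref{eq:pstar} and $\gm\le L^{-1/K}$, both $p_*-\eps$ and $p_*+\eps$ satisfy \eqref{eq:range}. By \eqref{eq:slope},
\[
\Theta(p_*-\eps)\ge1+\eps,\qquad\Theta(p_*+\eps)\le1-\eps.
\]
Hence $\ell^{p_*-\eps}H^1(G)=0$, and $\mathcal A_{p_*+\eps}$ separates points.

The group $G$ is infinite. If it had more than one end, some infinite subset with infinite complement would have finite edge boundary, and its indicator would be a nonzero class in $\ell^{p_*-\eps}H^1(G)$. So $G$ is one-ended, and Theorem~\ref{thm:BK} gives $|\cdim(\del G)-p_*|\le\eps$.
\end{proof}

\section{Estimates of defects of random presentations}
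\subsection{Statement of results}
In this section the lengths $L_1,\dots,L_m$ are prescribed, with $L=\max_iL_i$ and $\min_iL_i\ge L/K$. The relators are independent, and $r_i$ is uniform among the cyclically reduced words of length $L_i$. All estimates are uniform in the lengths.

\begin{prop}\label{prop:random}
The presentation is admissible with probability $1-O(1/L)$, and
\[
\E[\gm]=O\bigl((\log L)^2/L\bigr).
\]
\end{prop}

By Markov's inequality, $\gm\le(\log L)^3/L$ with probability $1-O(1/\log L)$. Theorem~\ref{thm:det} therefore has the following consequence.

\begin{theorem}\label{thm:lengths}
There is a constant $C$ such that, with probability $1-O(1/\log L)$, the group $G$ is hyperbolic and
\[
|\cdim(\del G)-p_*(L_1,\dots,L_m)|\le\frac{(\log L)^C}{L}.
\]
\end{theorem}

\subsection{Proof of Proposition~\ref{prop:random}}
The letters of a uniform reduced word form a stationary Markov chain. Its transition matrix is symmetric, has entries at most $\rho$, and has nontrivial eigenvalues $\pm\rho$. Its $k$-step transition probabilities thus differ from $1/(2n)$ by at most $\rho^k$. The word is cyclically reduced with probability at least $1-\rho>1/2$. Hence passing from a uniform reduced word to a uniform cyclically reduced word at most doubles the expectation of a nonnegative function.

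We first treat admissibility. Consider two distinct segments of length $P+1$ in the cyclic words $r_i^{\pm1}$. The law of each relator is invariant under rotation, so we may assume that neither segment wraps around the end of a relator. If the segments overlap with opposite orientations, they cannot spell the same word, because their overlap would be a nonempty reduced word equal to its own inverse. In every other case, expose the letters of the relators in order. If the segments spell the same word, each letter of the later segment is determined by a letter already exposed. This event therefore has probability at most $4\rho^{P+1}\le4L^{-3}$. There are $O(L^2)$ pairs of segments, which proves the first assertion.

We next estimate the traces. Let $2\le j\le P+2$, and let $u_1,\dots,u_{L_i-j+1}$ be the consecutive subwords of length $j$ of a uniform reduced word of length $L_i$. Define the function
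\[
V=\sum_a\bigl(1_{\{u_a\}}-\nu_j/2\bigr)
\]
on the reduced words of length $j$. Then
\[
\E\|V\|_2^2=\sum_{a,b}\bigl(\P(u_a=u_b)-\nu_j/2\bigr).
\]
The terms with $|a-b|<j$ are at most $1$. If $b-a=j-1+k$ with $k\ge1$, the first letter of $u_b$ comes $k$ steps after the last letter of $u_a$, so the term is at most $\rho^k$. Hence $\E\|V\|_2^2=O(jL)$, and the same bound holds for the cyclically reduced word $r_i$.

To pass from $V$ to $N_i-L_i\nu_j$, we add the $j-1$ segments that wrap around and then the contribution of $r_i^{-1}$. This gives
\[
\sum_{|u|=j}\bigl(N_i(u)-L_i\nu_j\bigr)^2\le4(\|V\|_2+j)^2.
\]
Therefore $\E[\Gamma_j]=O(PL)$, and summing over $j$ yields $\E[\gm]=O(P^2/L)$.\qed

\section{Conformal dimensions and quasi-isometry types of random groups}
\subsection{Dependence on the relator lengths}
Both models of the introduction reduce to that of Section~3 by conditioning. In this subsection, $L$ is the parameter of the model and $K=3$.

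In $\cG(n,m,L)$, the relators are conditionally uniform given their lengths. The number of cyclically reduced words of length $k$ is of order $(2n-1)^k$, so a.a.s.
\begin{equation}\label{eq:Glengths}
L-\log L\le L_i\le L\qquad(1\le i\le m).
\end{equation}

In $\cW(n,m,L)$, replace each relator by its cyclic reduction, which does not change $G$. The free reduction of a uniform word is uniform given its length. A nonempty cyclically reduced word $r$ has exactly $(2n-2)(2n-1)^{k-1}$ reduced extensions $wrw^{-1}$ with $|w|=k\ge1$, and this number does not depend on $r$. Thus the cyclic reduction is also uniform given its length $L_i$.

The length of the free reduction is the position at time $L$ of a walk on $\{0,1,\dots\}$ that, away from $0$, steps down with probability $1/(2n)$ and up otherwise. This walk visits $0$ finitely often, and the number of letters removed by cyclic reduction is tight. By the central limit theorem,
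\begin{equation}\label{eq:CLT}
\frac{L_i-(1-1/n)L}{\sqrt L}\quad\text{converges in law to a nondegenerate normal variable.}
\end{equation}
In particular, a.a.s.\ all the $L_i$ lie in $[L/3,L]$.

\begin{lemma}\label{lem:derivative}
Regard $p_*$ as a function of real variables $L_1,\dots,L_m\in[L/3,L]$. If $m=n-1$, then $p_*=2$. Otherwise, $\del p_*/\del L_i$ has the sign of $n-1-m$, and
\[
\Bigl|\frac{\del p_*}{\del L_i}\Bigr|\asymp\frac1{L(\log L)^2}.
\]
\end{lemma}
\begin{proof}
We have
\[
\frac{\del\log\Theta}{\del L_i}=(2-p)\,\frac{L_i^{1-p}}{\sum_jL_j^{2-p}},
\]
and the last fraction is of order $1/L$. Now differentiate $\log\Theta(p_*)=0$ and use \eqref{eq:slope} and \eqref{eq:pstar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By definition, $p_L=p_*(L,\dots,L)$. On the event \eqref{eq:Glengths}, Lemma~\ref{lem:derivative} gives $p_*(L_1,\dots,L_m)=p_L+O(1/L)$. The assertions follow from Theorem~\ref{thm:lengths} and \eqref{eq:pstar}.
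\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QI}]
Let $C_1$ be a constant valid in Theorems~\ref{thm:main} and~\ref{thm:lengths}.

(1) Take $C=C_1+3$. By Lemma~\ref{lem:derivative}, $p_L$ is monotone for large $L$, and
\[
|p_{L'}-p_L|\ge\bigl|p_{L+(\log L)^C}-p_L\bigr|\asymp\frac{(\log L)^{C_1+1}}{L}.
\]
For both groups, the error in Theorem~\ref{thm:main} is a.a.s.\ at most $(\log L)^{C_1}/L$. Their conformal dimensions therefore differ a.a.s.

(2) Hyperbolicity and conformal dimension are invariant under quasi-isometry. It is thus enough to show that $\P(\cdim(\del G)=z)\to0$ uniformly in $z\in\R$. By Theorem~\ref{thm:lengths}, this probability is at most $o(1)$ plus the probability that all the $L_i$ lie in $[L/3,L]$ and
\[
|p_*(L_1,\dots,L_m)-z|\le3(\log L)^{C_1}/L.
\]
Condition on $L_2,\dots,L_m$. By Lemma~\ref{lem:derivative}, this event confines $L_1$ to an interval of length $O((\log L)^{C_1+2})=o(\sqrt L)$. By \eqref{eq:CLT}, its probability tends to zero uniformly in the position of the interval. The statement about two samples follows by conditioning on one of them.
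\end{proof}

\subsection{Negative Euler characteristic}
A \emph{mapping torus} of a free group means an ascending HNN extension along an injective endomorphism. We need the following known results.
\begin{enumerate}
\item[(a)] A finitely presented $C'(1/6)$ group is virtually compact special~\cite{Wi,Ag}, and its quasiconvex subgroups are separable~\cite{HW}.
\item[(b)] A virtually compact special hyperbolic group of cohomological dimension at most two whose second $\ell^2$-Betti number vanishes is virtually free-by-cyclic~\cite{KL}. The free kernel may have infinite rank.
\item[(c)] Suppose that a finitely generated free-by-cyclic group contains no mapping torus of a nontrivial finitely generated free group. Then it is hyperbolic, and all its finitely generated subgroups are quasiconvex~\cite{Li}.
\item[(d)] The $\ell^2$-Betti numbers of a mapping torus of a finitely generated free group vanish~\cite{Lu}.
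\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:LQC}]
Since $\Theta(2)=m/(n-1)<1$, Proposition~\ref{prop:upper} a.a.s.\ applies with $p=2$. Its first conclusion shows that the second $\ell^2$-Betti number of $G$ is zero. Thus $G$ is virtually free-by-cyclic by (a) and (b); compare~\cite{KKW}.

Suppose that $H\le G$ is a mapping torus of a nontrivial finitely generated free group. It is not virtually cyclic, so it is nonamenable and has at least two limit points in $\del G$. By (d) and nonamenability, $\ell^2H^1(H)=0$. Proposition~\ref{prop:upper} gives a continuous function $f$ on $G\cup\del G$ with $df\in\ell^2$ that separates two limit points of $H$. The restriction of $f$ to $H$ has square-summable increments with respect to a finite generating set of $H$. Hence it lies in $\ell^2(H)+\R$, and $f$ is constant on the limit set of $H$. This is a contradiction.

By (c), every finitely generated subgroup of a certain finite-index subgroup of $G$ is quasiconvex. The same then holds in $G$, and (a) gives separability.
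\end{proof}

\subsection{The expression of the exponent $p_L$}
In terms of the polylogarithm $\Li_s(z)=\sum_{t\ge1}z^t/t^s$, the equation for $p_L$ reads
\[
L^{p-2}=\frac{4m(n-1)^2}{n(2n-1)}\,\Li_{-p}\Bigl(\frac1{2n-1}\Bigr).
\]
By the analytic implicit function theorem, $p_L$ is a convergent power series in $1/\log L$ for large $L$. Theorem~\ref{thm:main} therefore determines the conformal dimension to all orders in $1/\log L$. For example, put
\[
c_n=\frac{\kappa'(2)}{\kappa(2)}=\frac{(1-\rho)^3}{1+\rho}\sum_{t=2}^\infty t^2(\log t)\,\rho^{t-1}.
\]
Expanding $\log\kappa$ at $p=2$ shows that $G\sim\cG(n,m,L)$ a.a.s.\ satisfies
\[
\cdim(\del G)=2+\frac{\log\bigl(m/(n-1)\bigr)}{\log L-c_n}+O\Bigl(\frac1{(\log L)^3}\Bigr).
\]

\begin{thebibliography}{99}
\bibitem{Ag} I.~Agol, The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves, and J.~Manning), Doc. Math. \textbf{18} (2013), 1045--1087.
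\bibitem{AO} G.~N.~Arzhantseva and A.~Yu.~Ol'shanskii, The class of groups all of whose subgroups with lesser number of generators are free is generic, Math. Notes \textbf{59} (1996), 350--355.
\bibitem{BS} W.~Ballmann and J.~\'Swi\c{a}tkowski, On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes, Geom. Funct. Anal. \textbf{7} (1997), 615--645.
\bibitem{BK} M.~Bourdon and B.~Kleiner, Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, Groups Geom. Dyn. \textbf{9} (2015), 435--478.
\bibitem{DS} M.~Donoso-Echenique and E.~Silva, The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups, arXiv:2610.29502.
\bibitem{DM} C.~Dru\c{t}u and J.~M.~Mackay, Random groups, random graphs and eigenvalues of $p$-Laplacians, Adv. Math. \textbf{341} (2019), 188--254.
\bibitem{Fr} J.~Frost, Round trees and conformal dimension in random groups: low density to high density, preprint, 2022.
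\bibitem{Ga} H.~Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. (2) \textbf{97} (1973), 375--423.
\bibitem{Gr} M.~Gromov, Asymptotic invariants of infinite groups, London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge Univ. Press, 1993.
\bibitem{Ha} U.~Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, Invent. Math. \textbf{50} (1979), 279--293.
\bibitem{HW} F.~Haglund and D.~T.~Wise, Special cube complexes, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.
\bibitem{HK} M.~Hino and S.~Kanazawa, Asymptotic behavior of lifetime sums for random simplicial complex processes, J. Math. Soc. Japan \textbf{71} (2019), 765--804.
\bibitem{Ka} I.~Kapovich, Small cancellation stability and isomorphism rigidity for generic finitely presented groups, arXiv:2608.17238.
\bibitem{KSS} I.~Kapovich, P.~Schupp, and V.~Shpilrain, Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups, Pacific J. Math. \textbf{223} (2006), 113--140.
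\bibitem{KKW} D.~Kielak, R.~Kropholler, and G.~Wilkes, $\ell^2$-Betti numbers and coherence of random groups, J. Lond. Math. Soc. (2) \textbf{106} (2022), 425--445.
\bibitem{KL} D.~Kielak and M.~Linton, Virtually free-by-cyclic groups, Geom. Funct. Anal. \textbf{34} (2024), 1580--1608.
\bibitem{Li} M.~Linton, The geometry of subgroups of mapping tori of free groups, preprint, 2025.
\bibitem{Lu} W.~L\"uck, $L^2$-Betti numbers of mapping tori and groups, Topology \textbf{33} (1994), 203--214.
\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, Combinatorial Group Theory, Springer, 1977.
\bibitem{M1} J.~M.~Mackay, Conformal dimension and random groups, Geom. Funct. Anal. \textbf{22} (2012), 213--239.
\bibitem{M2} J.~M.~Mackay, Conformal dimension via subcomplexes for small cancellation and random groups, Math. Ann. \textbf{364} (2016), 937--982.
\bibitem{Ol} Y.~Ollivier, A January 2005 Invitation to Random Groups, Ensaios Mat. \textbf{10}, Soc. Brasil. Mat., 2005.
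\bibitem{Pa} P.~Pansu, Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{14} (1989), 177--212.
\bibitem{Wi} D.~T.~Wise, Cubulating small cancellation groups, Geom. Funct. Anal. \textbf{14} (2004), 150--214.
\end{thebibliography}

\end{document}
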